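\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\def\CX{{\mathbb C}}\def\QX{{\mathbb Q}}\def\ZX{{\mathbb Z}}
\def\GL{{\rm GL}}\def\trd{\operatorname{tr.deg}}\def\rk{\operatorname{rank}}
\def\ii{{\rm i}}\def\calR{{\cal R}}\def\calK{{\cal K}}\def\calU{{\cal U}}
\def\fp{{\mathfrak p}}\def\fq{{\mathfrak q}}\def\fm{{\mathfrak m}}
\def\fs{{\mathfrak s}}\def\fh{{\mathfrak h}}
\title{An Ax--Schanuel Theorem for Arbitrary\\ Linear Difference Equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{document}
\maketitle

\begin{abstract}
We prove an Ax--Schanuel theorem, with derivatives of all orders, for the solutions of $Y(x+1)=A(x)Y(x)$ that grow at most exponentially in vertical strips. The matrix $A\in\GL_p(\CX(x))$ is arbitrary. In particular nothing is assumed about its behavior at infinity, so the theorem applies, for example, to Bessel functions as functions of their order.
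\end{abstract}

\tableofcontents

\section{Introduction}\label{intro}

H\"older \cite{Ho} showed in 1887 that $\Gamma(x)$ and its derivatives are algebraically independent over $\CX(x)$. Hardouin and Singer \cite{HS} explained this by means of a Galois theory whose groups are differential algebraic. Their basic application (\cite{HS}, Corollary 3.2; see also \cite{Ha}) concerns meromorphic solutions of $z_i(x+1)-z_i(x)=a_i(x)\in\CX(x)$. These are differentially dependent over the field generated by $x$ and the periodic functions exactly when the $a_i$ have a {\em telescoper}. This means a nonzero homogeneous linear differential polynomial $L$ over $\CX$ with $L(a_1,\ldots,a_n)=g(x+1)-g(x)$ for some $g\in\CX(x)$. They also treated systems with a simple Galois group. For equations of any order, the differentially algebraic solutions were later determined by Adamczewski, Dreyfus and Hardouin \cite{ADH} and by Dreyfus \cite{Dr}.

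In these results all functions have the same argument. For different arguments, Adamczewski, Dreyfus, Hardouin and Wibmer \cite{ADHW} proved the algebraic independence of two irrational series satisfying equations with incommensurable steps. Di Vizio and Pellarin \cite{DP} proved the differential independence of functions $\Gamma(x-\zeta_i(x))$, with the $\zeta_i$ algebraic over the periodic functions and distinct modulo $\ZX$. Eterovi\'c and Padgett \cite{EP} conjectured an analogue for $\Gamma$ of Ax's theorem \cite{Ax}, and with Zhao \cite{EPZ} they studied the bialgebraic varieties of $\Gamma$.

In this paper both the equations and the arguments are arbitrary. We call a solution {\em standard} if it grows at most exponentially in vertical strips (Definition~\ref{std}). We call two nonconstant functions $u,\tilde u$ {\em related} if $mu+\tilde m\tilde u$ is constant for some nonzero integers $m,\tilde m$. Our main result ({\em cf.} Theorem~\ref{main}) is the following.

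\begin{quotation}\noindent{\em For $i=1,\ldots,n$ let $f_i$ be a tuple of $d_i$ standard solutions of linear difference equations over $\CX(x)$, and let each tuple be differentially independent over $\CX(x)$. If $u_1,\ldots,u_n$ are nonconstant, pairwise unrelated holomorphic functions on a domain, then for every $N$
\[\trd_\CX\CX\big(u_i,\,f_i^{(k)}(u_i) : i\le n,\ k\le N\big)\ \ge\ (N+1)\sum d_i+\rk(u),\]
where $\rk(u)$ is the generic rank of the Jacobian matrix.}\end{quotation}

Related arguments can be merged, because $f(mx+c)$ is standard when $f$ is. The theorem therefore reduces the problem for arbitrary arguments to the problem for one argument, which is the subject of \cite{HS}. For first order equations we obtain the following statement ({\em cf.} Corollary~\ref{first}). When $u_1=\cdots=u_n=x$ it becomes the criterion of Hardouin and Singer, which is an ingredient of its proof.

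\begin{quotation}\noindent{\em Let the $z_i$ be standard, with $z_i(x+1)-z_i(x)\in\CX(x)$, and let the $u_i$ be any nonconstant holomorphic functions. The inequality above holds for the $z_i^{(k)}(u_i)$ and all $N$ if and only if no class of related arguments gives rise to a telescoper.}\end{quotation}

For higher order equations we can show, for example ({\em cf.} Example~\ref{bessel}):

\begin{quotation}\noindent{\em For fixed $z\neq0$, the Bessel functions $J_x(z)$, $J_{x^2}(z)$, $J_{x+1/x}(z)$ and $J_{e^x}(z)$ are differentially independent over $\CX(x)$.}\end{quotation}

Section~\ref{standard} contains the definitions and tools, and Section~\ref{relations} the applications. In Section~\ref{reduction} we follow a counterexample to infinity and turn it into a counterexample in formal power series. In Section~\ref{formal} we sum these series and construct more derivations than a counterexample can have. The Appendix supplies the summation theory. We treat only the shift, and prove nothing about $q$-difference equations.

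The main difficulty comes from equations, such as Bessel's, whose solutions have different factorial growth rates. Their asymptotic theory goes back to Birkhoff and Trjitzinsky \cite{BT}. Their formal solutions involve \'Ecalle's level $1^+$ and need not be multisummable \cite{BFI}. We use sums having poles with very small residues, an idea that has a counterpart for $q$-difference equations in \cite{RSZ}. We also adapt Ax's use of differential forms, the relative Watson lemma of Malgrange and Ramis \cite{MR}, and the density arguments of Ramis and of Etingof \cite{Et}.

\section{Standard Solutions}\label{standard}

We write $X=e^{2\pi\ii x}$ and $\psi=\Gamma'/\Gamma$. Parenthetical references indicate where a statement is proved.

\begin{defin}\label{std} A function meromorphic on $\CX$ has {\em exponential growth} if, in each vertical strip, it is holomorphic and $O(e^{C|{\rm Im}\,x|})$ for some $C$ when $|{\rm Im}\,x|$ is large. It is {\em standard} if it also satisfies a nonzero homogeneous linear difference equation over $\CX(x)$. A fundamental matrix $Y$ of
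\begin{equation}\label{system} Y(x+1)=A(x)Y(x),\qquad A\in\GL_p(\CX(x)),\end{equation}
is {\em standard} if $Y$ and $Y^{-1}$ have exponential growth.
\end{defin}

The functions $\Gamma$, $\psi$, the incomplete Gamma function $\Gamma(x,z)$ and the Bessel functions of order $x$ are standard. The $1$-periodic functions of exponential growth form the field $\CX(X)$. So if $Y$ is a standard fundamental matrix, the standard solutions of (\ref{system}) are the vectors in $Y\cdot\CX(X)^p$.

\begin{thm}\label{main} For $i=1,\ldots,n$ let $f_i$ be a tuple of $d_i$ standard functions that is differentially independent over $\CX(x)$. Let $u_1,\ldots,u_n,v_1,\ldots,v_s$ be holomorphic on a connected open subset of $\CX^\ell$. Assume that the $u_i$ are nonconstant and pairwise unrelated, and that the $v_j$ are $\QX$-linearly independent modulo $\CX$. Then for every $N\geq 0$
\[\trd_\CX\CX\big(u_i,f_i^{(k)}(u_i),v_j,e^{v_j}: k\le N\big)\ \ge\ (N+1)\sum d_i+s+\rk(u,v).\]
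\end{thm}

Some growth condition is necessary. The function $f=\Gamma(X)$ is periodic and differentially transcendental. The equation $e^{2\pi\ii u_2}=e^{2\pi\ii u_1}+1$ defines unrelated arguments, and yet $f(u_2)=e^{2\pi\ii u_1}f(u_1)$.

\subsection{Formal and asymptotic solutions.}

By the formal classification (\cite{PS}, Ch.~6), (\ref{system}) has a formal fundamental matrix $\hat Y=\hat HE$, where $\hat H\in\GL_p(\CX((x^{-1/r})))$ for some $r$ and
\[E=\bigoplus_a e^{e_a(x)}x^{L_a},\qquad e_a=\mu_ax\log x+q_a(x)+\rho_a\log x.\]
Here $\mu_a\in\frac1r\ZX$, $\rho_a\in\CX$, $L_a$ is a nilpotent Jordan matrix, and $q_a$ is a linear combination of $x^{1/r},x^{2/r},\ldots,x$. We say that the system is {\em normalized} if
\begin{equation}\label{norm}\Big(\sum_a\ZX e_a\Big)\cap\big(\QX\,2\pi\ii x+\QX\log x\big)=0.\end{equation}
This can be achieved by substituting $Mx$ for $x$, with $M$ a positive integer. Indeed, subtract from each $e_a$ its image under a $\QX$-linear projection onto the second space in (\ref{norm}). Rational powers of $x$ are absorbed in $\hat H$, and rational powers of $X$ become periodic after the substitution.

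Under (\ref{norm}), the $e^{\pm e_a}$ and $\log x$ generate over the Puiseux series a domain, and the only shift-invariant elements of its fraction field are the complex numbers (\cite{PS}, Ch.~6). In particular, $\CX$-linearly independent elements of this domain have a nonzero Casoratian.

Sectors and directions lie on the Riemann surface of the logarithm, and only the part of a sector near its vertex is considered. An {\em asymptotic solution} on an open sector is a standard fundamental matrix $HE$ such that $H$ is holomorphic and asymptotic to $\hat H$ there.

\begin{defin}\label{sumdef} Let $\alpha\notin\frac\pi2\ZX$. A function $h$ is a {\em sum in the direction $\alpha$} of $\hat h\in\CX((x^{-1/r}))$ if the following hold.
\begin{enumerate}
\item[(S1)] $h$ is meromorphic on a sector $S$ of opening slightly more than $\pi$, bisected by $\alpha$. There is a finite set $\Sigma\subset\CX$ such that, for every $\rho>0$, $h$ is holomorphic and asymptotic to $\hat h$ on $S$ outside the discs $|x-\xi|\le e^{-\rho|\xi|}$, $\xi\in\Sigma+\ZX$. We call these discs {\em holes}.
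\item[(S2)] For each $\lambda\in[0,1)$ there are $\lambda'>\lambda$ and finitely many holomorphic functions on open sectors, all asymptotic to $\hat h$, whose differences are $O(\exp(-|x|^{\lambda'}))$. One of them is $h$ on a sector about $\alpha$. The sectors cover $|\arg x-\alpha|\le\pi/2\lambda$ or, when $\lambda=0$, a punctured disc in the variable $x^{-1/r}$.
\end{enumerate}
\end{defin}

\begin{prop}\label{summation} {\em (Section~\ref{appsum})} Let $\hat y_1,\ldots,\hat y_n\in t\CX[[t]]$ be nonzero and let $\theta$ be real. For each $i$ let some functions $h(y_i)$ with power series expansions be given. Assume that they are either holomorphic at $0$, or are sums, as functions of $x=y_i^{-r}$, in the direction taken by $\hat y_i^{-r}$ when $\arg t=\theta$. Let $k_0$ bound the orders of the poles of the $\hat y_i^{-r}$.

Let $F_1,\ldots,F_n$ be polynomials over $\CX\{t\}$ in the $y_i$ and $h(y_i)$, and let $\hat y$ be a formal solution of $F=0$ with nonzero Jacobian determinant. Then $F=0$ has a solution $y(t)$ that is holomorphic and asymptotic to $\hat y$ on $|\arg t-\theta|<\pi/2k_0$, outside the preimages of the holes. Every polynomial of the same kind that vanishes formally at $\hat y$ vanishes at $y(t)$ near the ray $\arg t=\theta$.
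\end{prop}

In particular sums are unique. In a given direction they form a field, and passage to the expansion is an embedding that commutes with the shift and with $d/dx$.

\begin{prop}\label{asymp} {\em (Section~\ref{appsol})} Let (\ref{system}) be normalized. Each of the following holds for all $\alpha$ outside a countable set.
\begin{enumerate}
\item A given Puiseux series in $1/x$ that satisfies a linear difference equation over $\CX(x)$ has a standard sum in the direction $\alpha$.
\item $\hat H$ has a sum $H_\alpha$, and $Y_\alpha=H_\alpha E$ is a standard fundamental matrix.
\item Suppose that $S$ contains the positive (resp.\ negative) real half-axis. Let $\calU$ be the group of matrices $I+B$ whose blocks $B_{ab}$ vanish unless $\mu_a<\mu_b$ (resp.\ $\mu_a>\mu_b$). There is a matrix $U\in\calU(\CX(X))$, with poles only over $\Sigma$, regular at $X=\infty$ and equal to $I$ at $X=0$, such that $Y_\alpha U^{-1}$ is an asymptotic solution on a sector about this half-axis.
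\end{enumerate}
\end{prop}

Thus every direction lies in a sector that carries an asymptotic solution. We shall often use the following remark.

\begin{quote}$(*)$ If $Y$ and $HE$ are standard fundamental matrices, then $H=YP(X)E^{-1}$ with $P$ rational. The entries of all derivatives of $(PE^{-1})^{\pm1}$ lie in one finitely generated $\CX$-algebra. So replacing the derivatives of order $\le N$ of $Y$ by those of $H$ changes a transcendence degree by an amount bounded independently of $N$. This holds for the functions, and also for their values away from poles.\end{quote}

\subsection{Contact forms.}

Let $u_i$ and $f_i^{(k)}(u_i)$ lie in a field $\cal M\supset\CX$ with a derivation $D$ over $\CX$ that obeys the chain rule, and assume $Du_i\neq0$. Put
\[\tau_N(f)=\trd_\CX\CX\big(u_i,f_i^{(k)}(u_i):k\le N\big).\]
The {\em contact forms} are the components of
\[\omega_{ik}=d\big(f_i^{(k)}(u_i)\big)-f_i^{(k+1)}(u_i)\,du_i\ \in\ \Omega_{{\cal M}/\CX}.\]
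The Lie derivative ${\cal L}(a\,db)=Da\,db+a\,d(Db)$ satisfies ${\cal L}\omega_{ik}=Du_i\cdot\omega_{i,k+1}$.

\begin{lem}\label{forms} If a nontrivial $\cal M$-linear combination of contact forms lies in a finite dimensional subspace stable under $\cal L$, then $\tau_N(f)\le(\sum d_i-1)N+O(1)$.\end{lem}
\begin{proof} Each application of $\cal L$ raises the highest order in the combination by exactly one. Modulo the subspace, this gives $N-O(1)$ independent relations among the forms of order $\le N$. These forms and the $du_i$ span the differentials of the generators of the field defining $\tau_N$.\end{proof}

Let $Y$ be a standard fundamental matrix of a normalized system, and let $d$ be the differential transcendence degree of its entries over $\CX(x)$. We call $u=(u_1,\ldots,u_n)$ {\em free} if the $u_i$ are nonconstant and pairwise unrelated. We call it {\em deficient} if
\[\tau_N(Y,\ldots,Y)\le(nd-1)N+O(1).\]
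Recall that the derivatives of order $\le N$ of a tuple of differential transcendence degree $d$ have transcendence degree $dN+O(1)$ (\cite{Ko}, Ch.~II). Hence, if the $f_i$ are differentially independent tuples that are differentially algebraic over $\CX(x,Y)$, then
\begin{equation}\label{compare}\tau_N(Y,\ldots,Y)\le\tau_N(f)+\sum(d-d_i)N+O(1).\end{equation}
So the conclusion of Lemma~\ref{forms} for $f$ implies that $u$ is deficient. For the same reason, a deficient $u$ remains deficient when a direct summand is added to the system.

\begin{prop}\label{key} {\em (Sections~\ref{reduction} and~\ref{formal})} A free tuple of holomorphic functions is not deficient.\end{prop}

\begin{proof}[Proof of Theorem~\ref{main}] We may assume that all the given functions are coordinates of standard solutions of one system. After dividing the $u_i$ by a common integer, we may assume that it is normalized. Let $\cal M$ be the field of meromorphic functions on the domain and let $D$ be a general directional derivative.

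The forms $\vartheta_j=e^{-v_j}d(e^{v_j})-dv_j$ are killed by $\cal L$. By Ax's work they are linearly independent over $\cal M$ (\cite{Ax}, proof of Theorem 3; see also \cite{Ki}, \S3). Lemma~\ref{forms} and Proposition~\ref{key} then show that the $\vartheta_j$ and the contact forms together are linearly independent.

Let $W$ be the span of the differentials of the generators in the theorem. Its dimension is the transcendence degree in question. The map $W\to{\cal M}^\ell$, $da\mapsto{\rm grad}\,a$, has rank $\rk(u,v)$. Its kernel contains the $\vartheta_j$ and the contact forms of order $\le N$.\end{proof}

\section{Differential Relations at Arbitrary Arguments}\label{relations}

\subsection{First order equations.}

Let $u_1,\ldots,u_n$ be nonconstant, and divide the indices into classes of related arguments. For each class $I$ choose a function $w_I$ with $u_i=m_iw_I+c_i$ for $i\in I$, where $0\ne m_i\in\ZX$ and $c_i\in\CX$.

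\begin{cor}\label{first} Let $z_1,\ldots,z_n$ be standard, with $z_i(x+1)-z_i(x)\in\CX(x)$. Put $\tilde z_i(x)=z_i(m_ix+c_i)$ and $\tilde a_i=\tilde z_i(x+1)-\tilde z_i(x)\in\CX(x)$. The inequality
\[\trd_\CX\CX\big(u_i,z_i^{(k)}(u_i):k\le N\big)\ge n(N+1)+\rk(u)\]
holds for all $N$ if and only if none of the families $(\tilde a_i)_{i\in I}$ has a telescoper.\end{cor}
\begin{proof} If there is no telescoper, each tuple $(\tilde z_i)_{i\in I}$ is differentially independent by \cite{HS}, Corollary 3.2. Apply Theorem~\ref{main} with the arguments $w_I$. If $L(\tilde a)=g(x+1)-g(x)$ for some class, then $L(\tilde z)-g\in\CX(X)$. The transcendence degree is then at most $(n-1)N+O(1)$.\end{proof}

\begin{ex} Take $z_i=\psi$, and assume that $mu_i+\tilde mu_j$ is not an integer constant for any $i\neq j$ and nonzero integers $m,\tilde m$. The poles of the $\tilde a_i$, $i\in I$, are then pairwise incongruent modulo $\ZX$. A difference $g(x+1)-g(x)$ never has exactly one pole in a class modulo $\ZX$, so there is no telescoper. Thus the inequality holds for $\psi$ and, by Theorem~\ref{main}, for $\Gamma$. This is a statement of the kind conjectured in \cite{EP}.\end{ex}

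\subsection{Higher order equations.}

\begin{cor}\label{higher} Let $f_1,\ldots,f_n$ be standard. Assume that none of them is a finite sum $\sum R_je^{\lambda_jx}$, with $\lambda_j\in\CX$ and $R_j$ rational in $x$ and in meromorphic functions of integer period. Then Theorem~\ref{main} applies with all $d_i=1$. If the tuple $(u_i(x))$ is free and differentially algebraic over $\CX(x)$, then the functions $f_i(u_i(x))$ are differentially independent over $\CX(x)$.\end{cor}
\begin{proof} By \cite{Dr}, a differentially algebraic meromorphic solution of a linear difference equation over $\CX(x)$ has the excluded form. This gives the first assertion. For the second, the derivatives of the $u_i$ generate a field of finite transcendence degree. A differential relation would therefore give $\tau_N(f)\le(n-1)N+O(1)$.\end{proof}

\begin{ex}\label{bessel} For $z\ne0$ the functions $J_x(z)$, $K_x(z)$ and $\Gamma(x,z)$ grow or decay factorially along $x_0+{\mathbb N}$. So Corollary~\ref{higher} applies to them.

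The Bessel and Neumann functions $J_x(2)$ and $N_x(2)$ give a fundamental matrix, with constant determinant, for $A=\left(\begin{smallmatrix}0&-1\\1&x\end{smallmatrix}\right)$. By \cite{HS}, Example 3.13, this system has $d=3$. So Theorem~\ref{main} applies with every $f_i$ equal to the triple $(J_x(2),J_{x-1}(2),N_x(2))$.\end{ex}

The next result extends the shift case of \cite{ADHW} to any number of steps and to derivatives.

\begin{cor} Let $h_1,\ldots,h_n\in\CX^*$ have pairwise irrational ratios. Let $\hat f_i\in\CX((1/x))\setminus\CX(x)$ satisfy a linear difference equation over $\CX(x)$ with step $h_i$. Then $\hat f_1,\ldots,\hat f_n$ are differentially independent over $\CX(x)$.\end{cor}
\begin{proof} By \cite{ADH}, each series $\hat f_i(h_ix)$ is differentially transcendental, and hence so are its standard sums $f_i$. By Proposition~\ref{summation}, a relation among the $\hat f_i$ gives a relation among the $f_i(x/h_i)$, for suitable directions of summation. This contradicts Theorem~\ref{main}.\end{proof}

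\section{Reduction to Formal Series}\label{reduction}

We prove Proposition~\ref{key} by induction on $n$. It is clear for $n=1$. In this section and the next, we assume it for all systems and fewer than $n$ arguments.

A {\em chart} for a normalized system consists of finitely many indices $i$, each declared {\em finite} or {\em infinite}, together with the following data.
\begin{itemize}
\item For a finite index, $x_i=y_i$, and $g_i$ is a differential transcendence basis chosen among the entries of $y_i^MY(y_i)$.
\item For an infinite index, $x_i=y_i^{-r}$, and $g_i$ is such a basis among the entries of $y_i^M\hat H(x_i)$.
\end{itemize}
Here $M$ is so large that all these entries are power series. Indices of the same type use the same basis. By Proposition~\ref{asymp}.2 and $(*)$, each basis has $d$ elements. A {\em lift} of the chart is a choice, for each infinite index, of a convex sector in $y_i$ and an asymptotic solution on it. It turns the $g_i$ into functions with bounded derivatives of every order.

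Let $\calR$ be the polynomial ring in the $y_i$ and in symbols for all derivatives of the $g_i$. It carries the derivations $\partial_i=\partial/\partial y_i$ and maps to $\CX[[y]]$. A prime $\fq\subset\calR$ is {\em formal} if it is the preimage of a prime $\fp\subset\CX[[y]]$. It is {\em free} if it contains no $y_i$ and the tuple $(x_i)$ is free in the fraction field of $\calR/\fq$. Contact forms and deficiency of $\fq$ are defined in this field, using the $y_i$ and $g_i$.

Let $c$ be the rank modulo $\fq$ of the gradients $(\partial_iF)_i$, $F\in\fq$. By {\em basic equations} of $\fq$ we mean elements $F_1,\ldots,F_c\in\fq$ having a Jacobian minor $\Delta\notin\fq$ of size $c$.

\begin{prop}\label{formalprop} {\em (Section~\ref{formal})} Consider a chart with fewer than $n$ indices, or with $n$ indices that are not all finite. The contact forms of a free formal prime are linearly independent.\end{prop}

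It follows that the basic equations generate such a prime locally:
\begin{equation}\label{generate}\mbox{for each }G\in\fq\mbox{ there is }Q\notin\fq\mbox{ with }QG\in(F_1,\ldots,F_c).\end{equation}
Indeed, over the fraction field of $\calR/\fq$, subtract from $dG$ the combination of the $dF_k$ that has the same gradient. What remains is a combination of contact forms that vanishes among the differentials of this field, so its coefficients are zero. Thus the $F_k$ span the conormal space of $\fq$. Nakayama's lemma, applied in a polynomial subring with finitely many variables, gives (\ref{generate}).

A sequence may tend to infinity at several unrelated speeds. We treat these one at a time. Let ${}^*\CX$ be an ultrapower of $\CX$ over $\mathbb N$. A {\em scale} is a subring $O\supset\CX$ that contains $a$ whenever $|a|\le|a'|$ for some $a'\in O$. It is a valuation ring, and we write $\fm$ for its maximal ideal. Given a lift, a {\em point} is a tuple $b$ of infinitesimals, with $b_i$ in the chosen sector or zero for infinite $i$. We put
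\[\fq(b,O)=\{F\in\calR : F(b)\in\fm\}.\]

\begin{lem}\label{descent} Let $\fq=\fq(b,O)$ be the preimage of $\fp\subset\CX[[y]]$. Let $b^0$ be a point at which $\fq$ vanishes. Assume that $\varepsilon=\|b-b^0\|$ is nonzero and lies in $F(b)O$ for some $F\in\fq$. Then $\fq(b,O[1/\varepsilon])$ is the preimage of a prime $\fp'\subsetneq\fp$.\end{lem}
\begin{proof} We have $\varepsilon\in\fm$, so evaluation at $b^0$ embeds $L={\rm Frac}(\calR/\fq)$ in $O$. Substituting $\zeta=b-b^0$ maps $L[[\zeta]]$ to the domain $\varprojlim O/\varepsilon^kO$. Let $\mathfrak a$ be the kernel. By Taylor's formula, its preimage under the map
\[\calR\to L[[\zeta]],\qquad G\mapsto\sum_\beta(\partial^\beta G\bmod\fq)\,\zeta^\beta/\beta!,\]
consists of the $G$ with $G(b)\in\bigcap\varepsilon^kO$. This is $\fq(b,O[1/\varepsilon])$.

The same formula maps $\CX[[y]]$ to $L'[[\zeta]]$, where $L'={\rm Frac}(\CX[[y]]/\fp)$. Since $L'[[\zeta]]$ is faithfully flat over $L[[\zeta]]$, it has a prime lying over $\mathfrak a$. Let $\fp'$ be its preimage in $\CX[[y]]$. Then $\fp'\subset\fp$. The inclusion is strict because $F(b)\notin\varepsilon^2O$.\end{proof}

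\begin{proof}[Proof of Proposition~\ref{key}] Suppose that $u$ is free and deficient. After clearing poles, the algebraic relations among the $u_i$ and $Y^{(k)}(u_i)$ define a closed analytic subset of $\CX^n$. Let $W$ be an irreducible component containing the image of $u$. The coordinates $x_i$ are free and deficient on $W$. Since $\dim W>0$, there is a sequence in $W$ tending to infinity. It defines an element of $({}^*\CX)^n$, which we again call $(x_i)$. By moving the terms of the sequence very slightly we may avoid, whenever necessary, countably many proper analytic subsets of $W$.

Call $i$ finite or infinite according as $x_i$ is. After a translation, the finite $x_i$ are nonzero infinitesimals. Write $i\sim j$ in two cases: both are finite and $x_i/x_j$ is infinitely close to a nonzero rational number, or both are infinite and $mx_i+\tilde mx_j$ is finite for some nonzero integers $m,\tilde m$. This is an equivalence relation. By substitutions $x_i=m_i\tilde x_i+c_i$ with $0\neq m_i\in\ZX$, we arrange that $i\sim j$ implies that $x_i/x_j-1$ is infinitesimal in the first case, and that $x_i-x_j$ is infinitesimal in the second. We replace the system by the direct sum of those satisfied by the $Y(m_ix+c_i)$, and normalize it. The coordinates on $W$ remain free and deficient.

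Choose a lift of the corresponding chart whose sectors contain the limiting directions of the $y_i$. For equivalent indices use the same branch and the same solution. The values of the $y_i$ form a point $b$. We may assume that $b_i\neq0$, and that $b_i\ne b_j$ for distinct indices of the same type. By $(*)$, the prime $\{F: F(b)=0\}$ is deficient.

If $O$ is the ring of finite elements, then $\fq(b,O)$ is the preimage of the maximal ideal of $\CX[[y]]$. We may therefore choose $O$ and $\fp$ such that $\fq=\fq(b,O)$ is the preimage of $\fp$, with $\fp$ of least possible height. Discard the indices with $b_i\in\fm$. Among the others, keep one index from each set of indices of the same type whose $b_i$ are congruent modulo $\fm$. Let $J$ be the set of remaining indices, and let $\fq_J$ be the restriction of $\fq$ to the chart they form.

The formal prime $\fq_J$ is free. First, no $x_i$ with $i\in J$ is constant modulo $\fm$. Second, a congruence $mx_i+\tilde mx_j\equiv{\rm const}$ implies $i\sim j$. It then implies $m=-\tilde m$ and that the constant is zero, so $b_i\equiv b_j$. Thus Proposition~\ref{formalprop} applies to $\fq_J$.

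Let $F_k$ be basic equations of $\fq_J$. Since $F_k(b)\in\fm$ and $\Delta(b)$ is a unit, Newton's method gives a common zero $b^0_J$ of the $F_k$ with $\|b_J-b^0_J\|\in\max|F_k(b)|\cdot O$. By (\ref{generate}), all of $\fq_J$ vanishes there. Complete $b^0_J$ to a point $b^0$ by giving each discarded index the value $0$, or the value of its representative. Modulo $\fq$, every element of $\calR$ equals the element obtained from it by the same substitution. Hence $\fq$ vanishes at $b^0$.

If $b^0\ne b$, Lemma~\ref{descent} applies with $F$ one of the $F_k$, $y_i$ or $y_i-y_j$, and contradicts the choice of $\fp$. So $b^0=b$. Then $J$ contains all indices, and $\fq=\{F:F(b)=0\}$ is deficient. This is impossible, because its contact forms are independent.\end{proof}

\section{Formal Relations}\label{formal}

In this section we prove Proposition~\ref{formalprop}.

\subsection{Summing a formal counterexample.}

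\begin{lem}\label{curve} Let $\fq$ be a free formal prime, with basic equations $F_1,\ldots,F_c$ whose minor $\Delta$ is taken with respect to $y_1,\ldots,y_c$. There is a tuple $\hat y$ of series in $t\CX[[t]]$ whose ideal in $\calR$ is exactly $\fq$, and such that $\hat y_j$ converges for $j>c$.\end{lem}
\begin{proof} Let $\fq$ come from $\fp$. Choose a prime $\fp_0\supset\fp$ of dimension one that does not contain $\Delta\prod y_i$, and parametrize it by $y^0(t)$. For large $m$, Hensel's lemma gives a solution $y(t,s)$ of $F=0$ over $\CX[[t,s]]$ with $y(t,0)=y^0$ and $y_j=y_j^0+t^ms_j$ for $j>c$. Let $\fp_1\subset\fp_0$ be its ideal in $\CX[[y]]$.

For $j>c$, let $D_jG$ be the Jacobian determinant of $F_1,\ldots,F_c,G$ with respect to $y_1,\ldots,y_c,y_j$. The derivation $D_j$ preserves $\fq$, and it acts on $y(t,s)$ as $t^{-m}\Delta\,\partial/\partial s_j$. Taylor expansion in $s$ therefore shows that $\fq$ maps into $\fp_1$. The $D_j$ also preserve $\fp_1$ and are independent modulo $\fp_1$, so $\fp_1$ has height at most $c$. The $F_k$ generate a prime of height $c$ in $\CX[[y]]_{\fp_0}$. This prime must be the localization of $\fp_1$, and so $\fp_1\subset\fp$. Thus $\calR/\fq$ embeds in $\CX[[t,s]]$.

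It remains to specialize $s$. The substitution $s_j=t^{m_j}$ is injective on a given finite dimensional subspace of $\CX[[t,s]]$ if the $m_j$ are large and increase fast enough. To see this, take a basis with distinct lexicographically least monomials. Injectivity persists under perturbations of sufficiently high order. Start with series $s_j(t)\in t\CX[[t]]$ for which the $y_j$, $j>c$, are polynomials. Then add monomials successively, for a sequence of finite dimensional spaces exhausting $\calR/\fq$. The added coefficients are $0$ or $1$, so the $\hat y_j$ converge.\end{proof}

By Lemma~\ref{forms}, applied in $\CX((t))$, it suffices to show that a free formal prime is not deficient. Suppose the contrary. Among the primes of $\CX[[y]]$ whose preimage is free and deficient, choose $\fp$ of least height, and let $\fq$ be its preimage. Take $\hat y$ as in Lemma~\ref{curve}, and put $F_j=y_j-\hat y_j(t)$ for $j>c$.

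Define $\calR'$ in the same way as $\calR$, but with three changes: the coefficients lie in $\CX\{t\}$, there are symbols for the derivatives of {\em all} entries of $y_i^MY$ or $y_i^M\hat H$, and $\Delta\prod y_i$ is inverted. Let ${\mathfrak I}\subset\calR'$ be the ideal of $\hat y$. A {\em site} is a lift of the chart together with a sector in $t$, on which $F=0$ has a holomorphic solution $y(t)$ asymptotic to $\hat y$ at which $\mathfrak I$ vanishes. At a site, the values of $\calR'$ generate a field $K$. It is stable under $d/dt$, and asymptotic expansion embeds it in $\CX((t))$.

Let $u_i$ be the value of $x_i$ at $y(t)$. By Propositions~\ref{summation} and~\ref{asymp}, every direction $\theta$ outside a countable set gives a site, with solutions $Y_\alpha$ at the infinite indices. We call these directions {\em good}. The tuple $u$ is free and deficient. By the induction hypothesis there are exactly $n$ indices, so some index is infinite. Number the indices so that $u_1$ has a pole of the largest order.

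\begin{lem}\label{glue} Two sites have the same $y(t)$ on any common subsector.\end{lem}
\begin{proof} Otherwise evaluate the two solutions at an infinitesimal $t$ where they differ, obtaining points $b\neq b^0$. Use the lift of the site that gives $b^0$, and let $O$ consist of the elements bounded by a power of $1/|t|$. Then $\fq(b,O)=\fq$, and $\fq$ vanishes at $b^0$. The two points are congruent modulo $\fm$, they agree in the coordinates $j>c$, and $\Delta(b^0)$ is a unit. Hence $\|b-b^0\|\in F_k(b)O$ for some $k\le c$.

Lemma~\ref{descent} gives a prime $\fp'\subsetneq\fp$. Its preimage lies in $\fq$, so it is free. The preimage contains $\{F:F(b)=0\}$, so it is deficient by $(*)$. This contradicts the choice of $\fp$.\end{proof}

The solution belonging to a good direction continues through the angle $\pi/2k_0$, along circular arcs that avoid the holes. So all good directions give continuations of one analytic germ $u$.

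\subsection{Real directions.}

The sums $H_\alpha$ may have poles along the real axis. We need sites at which these poles have been removed.

\begin{lem}\label{real} Let $\theta_0$ be a direction in which $u_1$ is asymptotically real, and let $\theta$ be a good direction close to it. Let $Y_\alpha$ be the solution used at the index $1$ for $\theta$, and let $H^0E=Y_\alpha U^{-1}$ be as in Proposition~\ref{asymp}.3. Replacing $Y_\alpha$ by $H^0E$ gives a site on a sector adjacent to $\theta_0$.\end{lem}
\begin{proof} {\em A deformation.} Regard $U$ as a periodic function of $x$ and put
\[H^{[s]}(x)=H^0(x)E(x)U(x+s)E(x)^{-1},\qquad\mbox{so that } H^{[0]}=H_\alpha.\]
Take one set $\Sigma$ for all the sums involved. Near the real half-axis we have $H^{[s]}-H^0=O(|x|^{-\kappa|x|})$ for some $\kappa>0$, provided that the distance from $x+s$ to $\Sigma+\ZX$ exceeds a fixed power of $1/|x|$. Solve $F=0$ with $H^{[s]}$ at the index $1$, and let $\Psi_G(t,s)$ be the value of $G\in\calR'$ at this solution.

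We have $\partial_sH^{[s]}=H^{[s]}E\cdot(U^{-1}U')(x+s)\cdot E^{-1}$, and $U^{-1}U'$ vanishes at $X=\infty$. Differentiating with respect to $x$ and expanding, we obtain a finite sum
\begin{equation}\label{flow}\partial_s\Psi_G=\sum_{w,\phi}w(u_1)\,\phi(u_1+s)\,\Psi_{\eta_{w\phi}G}.\end{equation}
Here $\phi$ runs over the functions $(X-\beta)^{-j}$ with $\beta\in e^{2\pi\ii\Sigma}$ and $j\ge1$. The $w$ are the distinct functions $e^{e_a-e_b}(\log x)^l$ with $(a,b)$ allowed in $\calU$, and we call $|\mu_a-\mu_b|>0$ the {\em weight} of $w$. The derivation $\eta_{w\phi}$ of $\calR'$ is the coefficient of $w\phi$ in the formulas for $\partial_s$ of the derivatives of $H^{[s]}$, corrected by a combination of the $\partial_i$ so that it kills $F_1,\ldots,F_n$.

We claim that every $\eta_{w\phi}$ preserves $\mathfrak I$. This implies the lemma. Indeed, take $G\in\mathfrak I$, and $t$ in a sector next to $\theta_0$ on which ${\rm Im}\,u_1>0$. By (\ref{flow}), all derivatives of $\Psi_G$ in $s$ vanish at $s=0$, so $\Psi_G=0$. Letting $s\to+\ii\infty$ turns $H^{[s]}$ into $H^0$.

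{\em Isolated holes.} Write each infinite $u_j$, $j\neq1$, as a formal Puiseux series $\hat u_j(x)=O(x)$ in $x=u_1$, and evaluate it by means of a long truncation. Fix a large constant $C$. Call a point $\xi\in\Sigma+\ZX$ along the half-axis {\em isolated} if each $\hat u_j(\xi)$ is at distance at least $|\xi|^{-C}$ from $\Sigma+\ZX$.

Each class modulo $\ZX$ contains runs $\xi,\xi+1,\ldots,\xi+m$ of isolated points, for any $m$ and with $|\xi|$ arbitrarily large. To see this, fix $j$ and a class in $\Sigma+\ZX$ for the value of $\hat u_j$. If $\hat u_j''=0$, the slope of $\hat u_j$ is irrational, so at most one point of a distant run fails. If $\hat u_j''\ne0$ and three points fail, then an integer multiple of the second divided difference of $\hat u_j$ lies within $O(|\xi|^{-C})$ of an integer. This is impossible, since it has the order of magnitude of $\hat u_j''(\xi)$, a fixed negative power of $|\xi|$. So the number of failures in a distant run is bounded independently of its length.

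{\em Proof of the claim.} Suppose that it fails. Among the $\eta_{w\phi}$ that do not preserve $\mathfrak I$, consider those of least weight $\mu$. Among these choose one with $\phi_0=(X-\beta)^{-j}$ and $j$ as large as possible. (Only finitely many act nontrivially on a given element, so we first fix $G_0\in\mathfrak I$ that one of them sends outside $\mathfrak I$, and make this choice among those that do so.)

Let $\xi$ be isolated, with $e^{2\pi\ii\xi}=\beta$, and put $R=|\xi|$. Call a quantity {\em negligible} if it is $O(R^{-(\mu+\kappa)R})$ for some $\kappa>0$. Let $y^0(t)$ solve $F=0$ with $H^0$ at the index $1$, and use its first argument $x=u_1^0(t)$ as a coordinate. Let $\mathbb D$ be the disc $|x-\xi|<R^{-C-1}$, and let $\mathbb A$ be $\mathbb D$ with the concentric disc of half the radius removed. The function
\[\Theta_G(x,z)=\Psi_G(t,z-x)\]
is holomorphic on ${\mathbb D}\times{\mathbb A}$. For $G\in\mathfrak I$ and $x\in\mathbb A$ we have $\Theta_G(x,x)=0$, by analytic continuation from the direction $\theta$.

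Integrate (\ref{flow}) in $z$, starting from the diagonal. This turns a bound $R^{-\nu R}e^{O(R)}$ on ${\mathbb A}\times{\mathbb A}$, valid for every $\Theta_G$ with $G\in\mathfrak I$, into the same bound with $\min(\mu,\nu+\mu_0)$ in place of $\nu$. Here $\mu_0$ is the least of all the weights. So the bound holds with $\nu=\mu$. Substituting it in (\ref{flow}) gives, up to a negligible error,
\begin{equation}\label{lead}\partial_z\Theta_{G_0}(x,z)=\sum w(x)\,\ell_{w\phi}(x)\,\phi(z).\end{equation}
The sum is over the pairs of weight $\mu$ with $\eta_{w\phi}G_0\notin\mathfrak I$, and $\ell_{w\phi}$ is the value of $\eta_{w\phi}G_0$ at $y^0$. By the maximum principle, (\ref{lead}) holds for all $x\in\mathbb D$.

Put $B(x)=\sum_w w(x)\ell_{w\phi_0}(x)$. We show that $B(\xi)$ is negligible. If $j=1$, integrate (\ref{lead}) around $z=\xi$. If $j>1$, write $\Theta_{G_0}=\sum c_{kl}(x-\xi)^k(z-\xi)^l$ with $k\ge0$. Vanishing on the diagonal gives $\sum_kc_{k,1-j-k}=0$. The right side of (\ref{lead}) has a pole of order at most $j$ at $z=\xi$. By Cauchy's estimates, the terms with $k\ge1$ therefore have a negligible sum. The term with $k=0$ is a fixed nonzero multiple of $B(\xi)$, up to a negligible error.

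The $m$ terms of $B$ have asymptotic expansions $w\hat\ell_w$, with nonzero Puiseux series $\hat\ell_w$. These expansions are linearly independent over $\CX$, so their Casoratian is nonzero by (\ref{norm}). It is the product of their exponential factors and a nonzero polynomial in $\log x$ with Puiseux coefficients. So the determinant of the values of the $m$ terms at $m$ consecutive isolated points has modulus at least $R^{-m\mu R}e^{-O(R)}$. But the sum of its columns is negligible, so it is $O(R^{-(m\mu+\kappa)R})$ for some $\kappa>0$. This contradiction proves the claim.\end{proof}

By Lemma~\ref{glue}, these sites give the same germ $u$. The solutions occurring at the index $1$ of our sites are now asymptotic solutions on sectors that cover all directions. We take $Y$ to be one of them.

\subsection{Derivations.}

Let $\calK$ be the field generated over $\CX$ by the $u_i$, the $Y^{(k)}(u_i)$, and the $X_i=e^{2\pi\ii u_i}$ for infinite $i$. Let $\fs$ be the set of derivations $\delta$ of $\calK$ over $\CX(u)$ such that
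\[\delta X_i=2\pi\ii\,m_iX_i,\qquad\delta\big(Y^{(k)}(u_i)\big)=(Ya_i)^{(k)}(u_i),\]
with $m_i\in\CX$ and $a_i\in{\rm gl}_p(\CX(X))$, and with $a_i=0$ for finite $i$. This is a Lie algebra. At each index, the bracket of $(m,a)$ and $(\tilde m,\tilde a)$ is $(0,[a,\tilde a]+m\tilde a'-\tilde ma')$.

\begin{lem}\label{torus} Let $Z=YP(X)$ occur at the index $1$ of one of our sites. Let $m\in\CX$, let $\nu:\sum\ZX e_a\to\CX$ be additive, and let $D_\nu$ be the diagonal matrix equal to $\nu(e_a)$ on the block $a$. Some $\delta\in\fs$ has
\[(m_1,a_1)=(m,\ PD_\nu P^{-1}-mP'P^{-1}).\]
Moreover, $X_1$ and $X_j$ are algebraically independent for each infinite $j\neq1$.\end{lem}
\begin{proof} Adjoin to the field $K$ of the site the functions $\log u_i$, for infinite $i$. The resulting differential field $K_1$ embeds in $\CX((t))(\log t)$, where every logarithmic derivative has the form $k/t+o(1/t)$ with $k\in\ZX$.

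Let $\Lambda$ be the group generated by the $2\pi\ii u_i$ and $e_a(u_i)$ for infinite $i$. Let $\Lambda_0$ consist of the $e\in\Lambda$ with $\exp e\in K_1$. The functions $\exp e$ have logarithmic derivatives in $K_1$, so representatives of distinct classes modulo $\Lambda_0$ are linearly independent over $K_1$. Every additive map $\nu:\Lambda/\Lambda_0\to\CX$ thus defines a derivation $\exp e\mapsto\nu(e)\exp e$ over $K_1$, which commutes with $d/dt$. It multiplies the asymptotic solution at each infinite index on the right by a constant diagonal matrix. So it restricts to an element of $\fs$.

By (\ref{norm}) and the form of logarithmic derivatives, the group $\ZX\,2\pi\ii x\oplus\sum\ZX e_a$ injects into $\Lambda/\Lambda_0$ under $x\mapsto u_1$. We may therefore prescribe $\nu$ on it, which proves the first assertion.

In particular $X_1$ is transcendental over $K_1$. If $X_1$ and $X_j$ are algebraically dependent over $K_1$, then some nontrivial monomial in them lies in $K_1$. It is not constant, because $u$ is free. It and $X_1$ are then algebraically independent over $\CX$, and hence so are $X_1$ and $X_j$.\end{proof}

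Let $f$ be a differential transcendence basis chosen among the entries of $Y$. Let $r_N$ be the rank over $\calK$ of the vectors $(\delta f^{(k)}(u_1))_{k\le N}$, $\delta\in\fs$. We estimate $r_N$ in two ways.

\begin{lem}\label{density} $r_N\ge dN-O(1)$.\end{lem}
\begin{proof} Let ${\mathbb J}=\GL_p(\CX[s]/s^{N+1})$, and write $jY(x)\in\mathbb J$ for the Taylor polynomial of $Y(x+s)$. Consider the $\CX(X)$-span of the $ja_1$, taken over the $\delta\in\fs$ with $m_1=0$. It is a Lie algebra. It is stable under $d/dx$, because $(1,0)$ occurs by Lemma~\ref{torus} with $Z=Y$. So it equals $\fh\otimes\CX(X)$ for a Lie subalgebra $\fh\subset{\rm Lie}\,\mathbb J$. We have $\delta(jY)=jY\cdot ja_1$, and $jY$ has bounded transcendence degree over $\CX(x,f,\ldots,f^{(N)})$. Hence $\dim\fh\le r_N+O(1)$.

Let ${\mathbb G}\subset\mathbb J$ be the smallest algebraic group whose Lie algebra contains $\fh$. The Lie algebra of $[{\mathbb G},{\mathbb G}]$ lies in $\fh$ (\cite{Bo}, \S7). By minimality, $\fh$ maps onto the Lie algebra of the unipotent part of ${\mathbb G}/[{\mathbb G},{\mathbb G}]$. Tori in $\mathbb J$ have dimension at most $p$. So $\dim{\mathbb G}\le\dim\fh+p$. By Chevalley's theorem, $\mathbb G$ is the stabilizer of a line $\CX v$ in a representation of $\mathbb J$.

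Let $Z=HE=YP$ be as in Lemma~\ref{torus}. Taking $\nu=0$ and subtracting a multiple of $(1,0)$, we see that $(jP)'(jP)^{-1}$ has values in $\fh$. So $jP(x)\in{\mathbb G}\cdot jP(x_0)$ for a fixed regular point $x_0$. Taking $m=0$, we see that $v_Z=jP(x_0)^{-1}v$ is an eigenvector of every $D_\nu$. It is therefore an eigenvector of the diagonal matrix $E_0(x)=\bigoplus e^{e_a(x)}I$. In projective space we get
\[[\,jY\cdot v\,]=[\,jZ\cdot v_Z\,]=[\,jH\cdot jE\cdot E_0^{-1}v_Z\,].\]
The entries of $jE\cdot E_0^{-1}$ are polynomials in $x^{\pm1/r}$ and $\log x$. So this point has a limit as $x\to\infty$ in the sector of $Z$. These sectors cover all directions. The holomorphic map $x\mapsto[jY(x)v]$ thus extends to $\infty$, and so it is rational. It follows that $jY$ lies in a coset of $\mathbb G$ defined over $\CX(x)$, and $dN\le\trd_{\CX(x)}\CX(x,jY)\le\dim\mathbb G$.\end{proof}

The opposite estimate rests on a variant of the classical fact that the abelian relations of a web form a finite dimensional space.

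\begin{lem}\label{web} Let $X_1,\ldots,X_l$ be elements of a field $\calK\supset\CX$ such that $X_1,X_j$ are algebraically independent for each $j>1$. Let $W_j\subset\calK$ be a finite dimensional $\CX(X_j)$-space. Then $W_1\cap(W_2+\cdots+W_l)$ has finite dimension over $\CX$.\end{lem}
\begin{proof} We use induction on $l$, the case $l=1$ being trivial. Take a derivation $D$ of $\calK$ over $\CX$ with $DX_l=0$ and $DX_1=1$, and let $k$ be its field of constants. Let $Q\in\calK[D]$ be a nonzero operator that kills $W_l$. It maps each $W_j$ into a finite dimensional $\CX(X_j)$-space. By induction it suffices to show that $W_1\cap\ker Q$ is finite dimensional.

The space $\ker Q$ is finite dimensional over $k$, and $X_1$ is transcendental over $k$. Fix finitely many generators of $\ker Q$ and of $W_1$. Choose a $k(X_1)$-basis of their span in which they have polynomial coordinates. These coordinates lie in $V\otimes V'$ for some finite dimensional $\CX$-spaces $V\subset k$ and $V'\subset\CX[X_1]$. The coordinates of an element of $W_1\cap\ker Q$ then lie in $(V\otimes\CX(X_1))\cap(k\otimes V')=V\otimes V'$.\end{proof}

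\begin{proof}[End of the proof of Proposition~\ref{formalprop}] Since $u$ is deficient, the contact forms of $f(u_1),\ldots,f(u_n)$ satisfy a nontrivial linear relation over $\calK$. By the induction hypothesis, this relation involves the index $1$. Evaluating it on $\delta\in\fs$ gives
\[\sum_i\ \sum_kc_{ik}\cdot\delta f^{(k)}(u_i)=0,\]
where the vectors $c_{ik}$ do not depend on $\delta$ and some $c_{1k}$ is nonzero. The term with index $i$ is zero if $i$ is finite. Otherwise it lies in a fixed finite dimensional $\CX(X_i)$-space. By Lemmas~\ref{torus} and~\ref{web},
\[\sum_kc_{1k}\cdot\delta f^{(k)}(u_1)=0\]
for all $\delta$ in a subspace of finite codimension in $\fs$. Differentiating this identity repeatedly with respect to $u_1$ gives $r_N\le(d-1)N+O(1)$. This contradicts Lemma~\ref{density}.\end{proof}

\section{Appendix}

\subsection{Summation Outside Small Discs}\label{appsum}

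We first extend the relative Watson lemma of \cite{MR} to sectors with holes. A family of discs $|t-t_j|\le r_j<|t_j|$ is {\em $\varepsilon$-thin} if
\[\sum_{\tau\le|t_j|\le2\tau}\frac1{\log(|t_j|/r_j)}\le\varepsilon\quad\mbox{for all small }\tau.\]
The holes in (S1) are $O(1/\rho)$-thin in any coordinate that is a power of $1/x$. We say that a function is {\em small of order $\kappa$} if it is $O(\exp(-|t|^{-\kappa}))$.

\begin{lem}\label{watson} Let $f$ be holomorphic and asymptotic to $0$ on a sector about the positive real axis. Assume that for each $\lambda\ge0$ there are $\lambda'>\lambda$ and a subsector $V_1$ about this axis with the following property.
\begin{enumerate}
\item If $\lambda=0$, there is a $C^1$ function $\tilde f$, asymptotic to $0$ on a punctured disc, such that $\bar\partial\tilde f$ and $(\tilde f-f)|_{V_1}$ are small of order $\lambda'$.
\item If $\lambda>0$, there is a sector $V$ of opening greater than $\pi/\lambda$, bisected by the axis, such that for every $\varepsilon>0$ there is a bounded $C^1$ function $\tilde f$ on $V$ of the following kind. The function $(\tilde f-f)|_{V_1}$ is small of order $\lambda'$, and so is $\bar\partial\tilde f$ outside an $\varepsilon$-thin family of discs disjoint from $V_1$.
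\end{enumerate}
Then $f=0$.\end{lem}
\begin{proof} Let $\lambda$ be the supremum of the orders to which $f$ is small on the axis. By the two constants theorem, $f$ is small of every order less than $\lambda$ on a subsector. So $\lambda=\infty$ implies $f=0$, by Phragm\'en--Lindel\"of. The Cauchy--Pompeiu formula for $t^{-m}\tilde f$, with $\tilde f$ as in 1, gives $|\tilde f|\le(C|t|)^mm^{m/\lambda'}$ for all $m$. Hence $\lambda>0$.

Suppose that $\lambda<\infty$, and apply 2. Use as coordinate a negative power $z$ of $t$, and rescale the orders, so that $V$ contains the half-plane ${\rm Re}\,z>0$ near infinity and $1<\lambda<\lambda'$. Fix $1<\nu<\min(\lambda,2)$ and $\nu<\kappa<\lambda$. For large $R$, let $\Omega$ be the set ${\rm Re}\,z>0$, $|z|>R$ with the discs removed, and put $R_1=R^{\lambda'/\kappa}$. Subtracting the Cauchy transform of $\bar\partial\tilde f|_\Omega$ from $\tilde f$ gives a bounded holomorphic function $f_R$ on $\Omega$ with
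\[f_R-\tilde f=O(\exp(-R^{\lambda'}/2)).\]
The function $f_R$ itself satisfies this bound on a disc ${\mathbb D}=\{|z-R_1|\le\delta R_1\}$, with $\delta$ fixed.

Put $G=\log|(z+R_1)/(z-R_1)|$ and $m(z)=\min(|z|/R_1,R_1/|z|)$. On the half-plane outside $\mathbb D$ we have $0<G\le Cm$, and the Laplacian of $G^\nu$ is
\[\nu(\nu-1)G^{\nu-2}|\nabla G|^2\ge c\,m^\nu|z|^{-2}.\]
Let $z_j,r_j$ be the centers and radii of the discs in this coordinate. Let $\chi_j(z)=\chi(|z-z_j|/|z_j|)$, where $\chi$ is a cutoff function equal to $1$ near $0$, with support so small that the $\chi_j$ vanish on the axis. Put
\[v=G^\nu-(CR/R_1)^\nu-\sum_j(2Cm(z_j))^\nu\,\chi_j(z)\,\frac{\log(|z_j|/|z-z_j|)}{\log(|z_j|/r_j)}.\]
The Laplacian of the sum is $O(\varepsilon m^\nu|z|^{-2})$ on $\Omega$. For small $\varepsilon$, $v$ is therefore subharmonic on $\Omega\setminus\mathbb D$. It is bounded above on $\partial\mathbb D$, and it is at most $0$ on the rest of the boundary and at infinity. The maximum principle gives $\log|f_R|\le O(1)-cR^{\lambda'}v$.

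For a large constant $C'$ we have $v(C'R)\ge(R/R_1)^\nu$. So $f$ is small on the axis of every order less than $\lambda'+\nu-\lambda'\nu/\kappa$. As $\kappa\to\lambda$, this number tends to $\lambda+(\lambda'-\lambda)(1-\nu/\lambda)>\lambda$. This is a contradiction.\end{proof}

Let $h$ be a sum. On a disc of fixed small radius about $\xi\in\Sigma+\ZX$, write $h=h_++h_-$, where $h_+$ is the regular part of the Laurent expansion outside the hole. Since (S1) holds for every $\rho$, Cauchy's formula shows that $h_-$ and its derivatives are $O(e^{-\rho'|\xi|})$ for $|x-\xi|\ge e^{-\rho|\xi|}$, whatever $\rho$ and $\rho'$ are. It follows that $h'$ is a sum. Sums in one direction are clearly also closed under addition, multiplication and the shift, and under inversion when the series is nonzero.

\begin{proof}[Proof of Proposition~\ref{summation}] Fix $\lambda\ge0$, and let $k_i$ be the order of the pole of $\hat y_i^{-r}$. We replace each sum $h$ at the index $i$ by a smooth function $\tilde h$. If $\lambda/k_i<1$, we patch the functions of (S2) for $\lambda/k_i$ by a partition of unity in $\arg x$. If $\lambda/k_i\ge1$, we use $h$ on $S$, with $h_-$ cut off smoothly inside the holes of radius $e^{-\rho|\xi|}$. In both cases $\tilde h$ is asymptotic to $\hat h$, together with its first derivatives.

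Let ${\cal J}(t)$ be a long truncation of the formal Jacobian matrix. Its inverse is $O(|t|^{-C})$. Take $m$ large compared with $C$. The map $y\mapsto y-{\cal J}^{-1}\tilde F(t,y)$ is then a contraction on the ball of radius $|t|^m$ about a sufficiently long truncation of $\hat y$. Its fixed point $\tilde y(t)$ is a $C^1$ solution of the modified equations, asymptotic to $\hat y$ together with its first derivatives. It is defined on a sector of opening greater than $\pi/\lambda$ about $\theta$, or on a punctured disc if $\lambda=0$.

Differentiating the equations shows that $\bar\partial\tilde y$ is bounded by a power of $1/|t|$ times the largest of the $|\bar\partial\tilde h(\tilde y_i)|$. For $\lambda=k_0$ this gives the required solution $y$. For every $\lambda$, it shows that $\bar\partial\tilde y$ is small of an order greater than $\lambda$ outside the preimages of the holes. These lie in an $O(1/\rho)$-thin family of discs that avoids a sector about $\theta$, and they are absent when $\lambda=0$. The contraction also shows that $\tilde y-y$ is small of an order greater than $\lambda$ near the ray. So if a polynomial vanishes formally at $\hat y$, its value at $y(t)$ satisfies the hypotheses of Lemma~\ref{watson}.\end{proof}

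\subsection{Construction of Asymptotic Solutions}\label{appsol}

We now prove the three parts of Proposition~\ref{asymp}.

\begin{proof}[Proof of part 1] We use the classical method of Laplace integrals ({\em cf.} \cite{No}). Let $\hat f=\sum c_\nu x^{-\nu}$ satisfy $\sum a_j(x)\hat f(x+j)=0$, with polynomials $a_j$. After subtracting initial terms we would lose homogeneity, so we argue with $x^{-m}\hat f$ instead, and assume that all $\nu>0$. The series $\hat\varphi=\sum c_\nu\zeta^{\nu-1}/\Gamma(\nu)$ satisfies
\[\sum a_j(d/d\zeta)\big(e^{-j\zeta}\hat\varphi\big)=0.\]
This differential equation has entire $2\pi\ii$-periodic coefficients, and finitely many singular points modulo $2\pi\ii$. Its formal solutions at $0$ are multisummable \cite{BBRS,MR}. We use this in the following form. Outside finitely many directions, $\hat\varphi$ is the expansion of a true solution $\varphi$ which satisfies the analogue of (S2) at $\zeta=0$ for every $\kappa\ge0$ in place of $\lambda$.

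Choose $\alpha$ so that $\arg\zeta=-\alpha$ is such a direction and this ray meets no singular point. Continue $\varphi$ along the ray into a right or left half-plane without singular points. Let $T$ be translation by $2\pi\ii$ on the space of solutions there. For $\zeta_0$ far out on the ray, put
\[f(x)=\int_0^{\zeta_0}e^{-x\zeta}\varphi\,d\zeta+\int_{\zeta_0}^{\zeta_0+2\pi\ii}e^{-x\zeta}\,(1-X^{-1}T)^{-1}\varphi\,d\zeta.\]
This function is meromorphic on $\CX$ and has exponential growth. When ${\rm Im}\,x\ll0$, the second term is the integral of $e^{-x\zeta}\varphi$ from $\zeta_0$ to $\zeta_0+\ii\infty$. So $f$ does not depend on $\zeta_0$, or on a small rotation of the ray.

The first term is asymptotic to $\hat f$ for $|\arg x-\alpha|<\pi/2$. The second is at most a constant times $\|(1-X^{-1}T)^{-1}\|\exp(2\pi|x|-{\rm Re}\,x\zeta_0)$. Since $|\zeta_0|$ is arbitrary, (S1) holds, with $e^{2\pi\ii\Sigma}$ the spectrum of $T$.

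For (S2), take $\kappa=\lambda/(1-\lambda)$. Form the Laplace integrals, over short segments starting at $0$, of the functions attached to $\varphi$ and $\kappa$. This widens the range of directions from $\pi/\kappa$ to $\pi+\pi/\kappa=\pi/\lambda$. It turns differences of order $\kappa'>\kappa$ into differences of every order less than $\kappa'/(1+\kappa')$, and this number exceeds $\lambda$. So $f$ is a sum of $\hat f$. By uniqueness of sums, it satisfies the difference equation.\end{proof}

\begin{proof}[Proof of part 2] Let $\hat\psi$ be the Stirling expansion of $\psi$, so that $\hat\psi(x+1)=\hat\psi(x)+1/x$. The series $\hat\psi-\log x$ has a sum, given by $\psi(x)$ or by $\psi(1-x)$ plus a constant. We extend summation to polynomials in $\log x$ coefficientwise.

Consider $\hat B=\hat Y'\hat Y^{-1}$ and $\hat\Phi_{kl}=\hat Y\epsilon_{kl}\hat Y^{-1}$, where $\epsilon_{kl}$ is a matrix unit with $k,l$ in the same block. These matrices are polynomials in $\hat\psi$ with Puiseux coefficients. They satisfy
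\[\hat B(x+1)=A\hat BA^{-1}+A'A^{-1},\qquad\hat\Phi_{kl}(x+1)=A\hat\Phi_{kl}A^{-1}.\]
Comparing powers of $\hat\psi$ shows that their coefficients satisfy linear difference equations over $\CX(x)$. By part 1, they have standard sums $B$ and $\Phi_{kl}$.

Fix a block $a$, and a column $l$ in it on which $L_a$ vanishes. This column of $\hat Y$ is $e^{e_a}\hat h\hat v$, where $\hat h$ is a Puiseux series and one coordinate of the vector $\hat v$, say the first, is $1$. The columns of $\hat\Phi_{ll}$ are multiples of $\hat v$, so $\hat v$ has a sum $v$. The first coordinate of $\hat B\hat v$ is $e_a'+\hat h'/\hat h$, so $\hat h'/\hat h$ has a sum $\beta$. The other columns of the block are obtained by applying the $\hat\Phi_{kl}$. It therefore suffices to show that $\hat h$ has a sum $h$ and that $e^{e_a}hv$ is standard.

On a subsector of $S$ about $\alpha$ that avoids the real directions, let $h=\exp\int\beta$, normalized to be asymptotic to $\hat h$. It satisfies (S2), by integration of the functions attached to $\beta$. The quotient $h(x+1)/h(x)$ has the same logarithmic derivative and expansion as the sum of $\hat h(x+1)/\hat h(x)$. So $e^{e_a}hv$ solves (\ref{system}).

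Taking $\alpha$ near $\pm\pi/2$, we obtain fundamental matrices on an upper and on a lower half-plane. They and their inverses grow at most exponentially in vertical strips. The germs of solutions that are holomorphic at $x+m$ for all large integers $m$ form a holomorphic vector bundle on $\CX/\ZX=\CX^*$. The two matrices extend this bundle to the projective line. A meromorphic frame of the extension is a standard fundamental matrix.

Applying $\Phi_{ll}$ to its columns gives a nonzero standard solution $z=z_1v$. The vector $z'-Bz$ is also a standard solution. It equals $\gamma z$, where
\[\gamma=z_1'/z_1-e_a'-\beta.\]
Hence $\gamma\in\CX(X)$. Enlarge $\Sigma$ to account for the poles of $\gamma$. The distant zeros and poles of $z_1$ in $S$ then lie in the holes. By (\ref{system}), the number of poles in a hole, counted with multiplicity, is bounded.

Integrate $(x-\xi)^k\gamma$ over $|x-\xi|=e^{-|\xi|}$, and let $\xi\to\infty$ in a class modulo $\ZX$. The contribution of $e_a'+\beta$ tends to $0$. For $k=0$ we find that the residue of $\gamma$ is an integer, and that the number of zeros of $z_1$ in the hole is bounded. For $k\ge1$ we then find that the pole of $\gamma$ is at most simple. After dividing $z$ by a rational function of $X$, we may thus assume that $\gamma$ is a Laurent polynomial in $X$.

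The sector $S$ contains subsectors of both the upper and the lower half-plane. On these, $\log|z_1|\le O(|x|^2)$ by (\ref{system}). If $\gamma$ were not constant, $\exp\int\gamma$ would violate this bound. So $\gamma$ is constant. It lies in $2\pi\ii\ZX$, because $z$ and $e^{e_a}hv$ are both solutions. We may therefore assume that $z=e^{e_a}hv$. This continues $h$ meromorphically to $S$. Integrating $\beta$ along paths that avoid the holes gives (S1).\end{proof}

\begin{proof}[Proof of part 3] Fix a class $\xi_0+\ZX$ with $\xi_0\in\Sigma$. Let $\xi$ tend to infinity in it along the half-axis, and put $R=|\xi|$. Work on discs of a fixed small radius about these points, where $A$ is holomorphic and invertible. There $Y_\alpha=Y_1P$, where $Y_1$ is a holomorphic invertible solution and $P$ is one meromorphic germ, repeated periodically.

The Iwasawa decomposition over the ring of convergent series gives $P=P_1P_2U_0$. Here $P_1$ is holomorphic and invertible, $U_0$ has values in $\calU$, and $P_2$ has nonzero blocks only where $\mu_a=\mu_b$. Thus
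\[H_\alpha\cdot EU_0^{-1}E^{-1}=(Y_1P_1E^{-1})\cdot(EP_2E^{-1}).\]
Outside the hole of radius $e^{-\rho R}$, for any $\rho$, we have $EU_0^{\pm1}E^{-1}=I+O(R^{-\kappa R})$ for some $\kappa>0$. So the left side and its inverse are polynomially bounded there.

The factors $x^{\mu_ax}$ cancel in $EP_2E^{-1}$, so this conjugation changes norms by at most $e^{O(R)}$. Hence $(Y_1P_1E^{-1})^{\pm1}$ is bounded by $e^{O(R)}$ on the boundary of the fixed disc, and therefore inside it. It follows that $P_2^{\pm1}$ is bounded by $e^{CR}$ on the boundary of the hole, with $C$ independent of $\rho$. So $P_2$ is holomorphic and invertible.

Now match principal parts successively along the lower central series of $\calU$. This gives $U\in\calU(\CX(X))$, regular except over $\Sigma$, such that $U_0U^{-1}$ is holomorphic for each class. Multiplying on the left by a constant matrix, we arrange that $U=I$ at $X=0$. The matrix $H_\alpha EU^{-1}E^{-1}$ is holomorphic on the fixed discs. Outside them it is asymptotic to $\hat H$ on a sector about the half-axis. By the maximum principle it is asymptotic to $\hat H$ on the whole sector.\end{proof}

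\end{document}
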